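\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand{\cube}{\mathscr{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Cubes are the only obstruction to Enflo type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hamming cube $\cube_n=\{-1,1\}^n$ needs distortion of order at least $n^{1-1/p}$ to embed in a metric space of Enflo type $p$. We prove a converse which holds for every metric space $\M$: if $1<p\le2$ and $\M$ does not have Enflo type $p$, then the distortion of $\cube_n$ in $\M$ is at most $n^{1-1/p}$ for all $n$. It follows that Enflo type and the metric type of Bourgain, Milman and Wolfson (1986) have the same critical exponent in $[1,2]$, and that a metric space has nontrivial Enflo type if and only if it does not contain the cubes uniformly. We also obtain a metric form of the Maurey--Pisier theorem for type. If the critical exponent $p$ is less than $2$, then $\M$ contains almost isometrically the cubes equipped with a function of the Hamming distance that grows like $j^{1/p+o(1)}$. An example shows that the error term cannot be removed. Finally, we extend the bounds of Cordero-Erausquin and Eskenazis for nonlinear quotients of the cube to every target which does not contain the cubes uniformly. The proofs apply scalar influence inequalities, obtained from the heat flow, to the distances of an extremal map.
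\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We write $\cube_n$ for $\{-1,1\}^n$, $\sigma_n$ for its normalized counting measure, and $\rho(x,y)$ for the number of coordinates in which $x$ and $y$ differ. For $S\subseteq[n]=\{1,\dots,n\}$, the point $x^S$ is obtained from $x$ by changing the signs indexed by $S$, and $x^j=x^{\{j\}}$. To a map $f$ from $\cube_n$ to a metric space $(\M,d)$ we attach its diagonal, its edges and its gradient,
\[
\D f(x)=d\big(f(x),f(-x)\big),\qquad \dd_jf(x)=d\big(f(x),f(x^j)\big),\qquad |\nabla f|_p=\Big(\sum_{j=1}^n(\dd_jf)^p\Big)^{1/p}.
\]
The space $\M$ has \emph{Enflo type} $p\in[1,\infty)$ \cite{Enf69,Enf78} if there is $T<\infty$ such that, for all $n$ and $f$,
\begin{equation}\label{eq:enflo}
\|\D f\|_{L_p(\sigma_n)}\le T\,\big\||\nabla f|_p\big\|_{L_p(\sigma_n)}.
\end{equation}
It has \emph{BMW type} $p\in[1,2]$, after Bourgain, Milman and Wolfson \cite{BMW86}, if instead
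\begin{equation}\label{eq:bmw}
\|\D f\|_{L_2(\sigma_n)}\le T\,n^{\frac1p-\frac12}\big\||\nabla f|_2\big\|_{L_2(\sigma_n)}.
\end{equation}
Each of these conditions implies the weak inequality
\begin{equation}\label{eq:weak}
\E\,\D f\le T\,n^{1/p}\max_{j,x}\dd_jf(x).
\end{equation}
Denote by $c_\M(X)$ the infimum of the bi-Lipschitz distortions of maps $X\to\M$. The cube carries the metric $\rho$ unless another one is indicated. An immediate consequence of \eqref{eq:weak} is
\begin{equation}\label{eq:lower}
c_\M(\cube_n)\ge T^{-1}n^{1-\frac1p}.
\end{equation}

For Banach spaces these notions are well understood. Rademacher type $p$ implies BMW type and Enflo type of every smaller exponent \cite{BMW86,Pis86}, and Ivanisvili, van Handel and Volberg \cite{IVV20} showed that it is equivalent to Enflo type $p$. The theorem of Maurey and Pisier \cite{MP76}, together with that of Krivine \cite{Kri76}, explains every failure of type: an infinite-dimensional space whose types have supremum $p$ contains the spaces $\ell_p^n$ almost isometrically. These results lie at the beginning of the Ribe program, surveyed in \cite{Nao12}.

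For general metric spaces, the basic structural result is the theorem of \cite{BMW86} that $\M$ has no BMW type $p>1$ if and only if $c_\M(\cube_n)=1$ for all $n$. It leaves two problems, which to our knowledge have remained open.
\begin{enumerate}
\item[(I)] Does the same theorem hold for Enflo type? More precisely, do \eqref{eq:enflo} and \eqref{eq:bmw} have the same critical exponent in every metric space?
\item[(II)] What does a metric space contain when its critical exponent lies strictly between $1$ and $2$?
\end{enumerate}
The linear theory is not a safe guide to such questions. Bourgain's dichotomy for trees fails in general metric spaces \cite{MN13}. Scaled Enflo type agrees with Enflo type in Banach spaces \cite{MN07,IVV20}, but was recently shown to differ from it in general \cite{FXZDL26}.

The argument of \cite{BMW86} rests on the fact that a nearly extremal map for \eqref{eq:bmw} with $p=1$ has edges of nearly equal length on most subcubes. Inequality \eqref{eq:enflo}, in contrast, also constrains maps for which almost all edges have length zero, and about such maps \eqref{eq:bmw} says very little. They are the subject of the work of Cordero-Erausquin and Eskenazis \cite{CE23}. These authors combined the heat flow formula of \cite{IVV20} with hypercontractivity to prove vector-valued forms of Talagrand's influence inequality \cite{Tal94}. They then used these inequalities as metric invariants, which obstruct embeddings of quotients of the cube with sparse boundaries.

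In this paper we solve (I) and (II). Like \cite{CE23}, we work with influence inequalities, but we use them to \emph{construct} embeddings. Applied to the distances between values of $f$, the scalar inequality shows that a map which violates \eqref{eq:enflo} by a large factor has almost deterministic distances on random subcubes, however sparse its edges are.

\medskip
\noindent\textbf{Asymptotic notation.} We write $a\lesssim b$ when $a\le Cb$ for an absolute constant $C$, and we list in a subscript any parameters on which $C$ may depend. Terms $o(1)$ may depend on $\M$. The letters $x$ and $y$ under an expectation denote independent uniform points of the cube, unless stated otherwise.

\subsection{Influence inequalities or cubes}
Our main result is formulated with an inequality stronger than \eqref{eq:enflo} and \eqref{eq:bmw}, modelled on Talagrand's $L_1$ Poincar\'e inequality \cite{Tal93}.

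\begin{definition}
A metric space $\M$ has \emph{gradient type} $p\in[1,2]$ with constant $T$ if, for all $n$ and all $f:\cube_n\to\M$,
\begin{equation}\label{eq:grad}
\E\,\D f\le T\,\E|\nabla f|_p.
\end{equation}
A \emph{gauge} is a function $\omega:\{0,1,2,\dots\}\to[0,\infty)$ with $\omega(1)=1$ such that $\omega\circ\rho$ is a metric on every cube. We say that $\M$ \emph{contains the $\omega$-cubes} if $c_\M(\cube_n,\omega\circ\rho)=1$ for all $n$.
\end{definition}

Gradient type $p$ implies both Enflo type $p$ and BMW type $p$ (Lemma~\ref{lem:moments}). By the triangle inequality, every metric space has gradient type $1$ and every gauge satisfies $\omega(j)\le j$.

\begin{theorem}[Influence inequality or cubes]\label{thm:main}
Let $p\in(1,2]$. Every metric space $\M$ has at least one of the following properties.
\begin{enumerate}
\item[(a)] $\M$ has gradient type $p$.
\item[(b)] $\M$ contains the $\omega$-cubes for some gauge satisfying $\omega(j)\ge j^{1/p}$ for all $j$.
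\end{enumerate}
In particular, if $\M$ does not have Enflo type $p$, then
\begin{equation}\label{eq:upper}
\forall\,n\in\N,\qquad c_\M(\cube_n)\le n^{1-\frac1p}.
\end{equation}
\end{theorem}

Thus \eqref{eq:lower} has a converse, and a lower bound on the distortion of a single cube is enough to certify Enflo type. The restriction $p\le2$ is needed. The real line has no Enflo type $p>2$, while $c_\R(\cube_n)$ grows exponentially.

\subsection{Comparison of the notions of metric type}
Let $p_\M\in[1,\infty]$ be the supremum of those $p$ for which $\M$ has Enflo type $p$. The next theorem answers (I).

\begin{theorem}[The critical exponents coincide]\label{thm:compare}
Let $1\le q<p<\infty$, and suppose that $\M$ satisfies \eqref{eq:weak} with exponent $p$. Then $\M$ has Enflo type $q$. If $q\le2$, it also has gradient type $q$ and BMW type $q$. Consequently, for every metric space $\M$:
\begin{enumerate}
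\item[(i)] $\M$ has Enflo type $q$ for all $q\in[1,p_\M)$;
\item[(ii)] the supremum of the BMW types of $\M$ is $\min\{p_\M,2\}$;
\item[(iii)] $p_\M=1$ if and only if $c_\M(\cube_n)=1$ for all $n$.
\end{enumerate}
\end{theorem}

Even (i) is not a formal statement, because the moment in \eqref{eq:enflo} changes with the exponent. The loss of the endpoint $q=p$ is unavoidable; see Section~\ref{sec:endpoint}.

\subsection{A Maurey--Pisier theorem for type}
Problem (II) has the following answer.

\begin{theorem}[Cubes at the critical exponent]\label{thm:mp}
Suppose that $\M$ does not have Enflo type $2$. Then $p_\M\le2$, and $\M$ contains the $\omega$-cubes for a gauge such that
\begin{equation}\label{eq:gauge}
j^{1/p_\M}\le\omega(j)\le j^{1/p_\M+o(1)}\qquad(j\to\infty).
\end{equation}
Hence, for every $r\in[1,p_\M]$,
\begin{equation}\label{eq:exponent}
c_\M\big(\cube_n,\|\cdot\|_r\big)=n^{\frac1r-\frac1{p_\M}+o(1)}\qquad(n\to\infty).
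\end{equation}
If, in addition, $\M$ has Enflo type $p_\M$ or BMW type $p_\M$, then $\sup_nc_\M(\cube_n,\|\cdot\|_{p_\M})<\infty$.
\end{theorem}

When $p_\M=1$ the gauge is necessarily $\omega(j)=j$. For larger exponents the literal analogue of the linear theorem is false, so the error term in \eqref{eq:gauge} is needed.

\begin{theorem}[No bounded distortion in general]\label{thm:example}
For every $p\in(1,2)$ there is a metric space $\M$ with $p_\M=p$ such that $c_\M(\cube_n,\|\cdot\|_r)\to\infty$ as $n\to\infty$, for every $r\in[1,\infty)$.
\end{theorem}

\subsection{Influences and nonlinear quotients of the cube}
The absence of cubes also forces a logarithmic gain of the kind found by Kahn, Kalai and Linial \cite{KKL88}. Vector-valued inequalities of this kind were proved in \cite{CE23,IS24} under linear hypotheses on the target.

\begin{theorem}[Influence inequality in spaces without cubes]\label{thm:kkl}
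Let $1<p<\min\{p_\M,2\}$. There is $C=C(\M,p)$ such that, for all $n$ and all $f:\cube_n\to\M$,
\begin{equation}\label{eq:kkl}
\E\,d\big(f(x),f(y)\big)^p\le C\sum_{j=1}^n\|\dd_jf\|_\infty^p\,\frac{\eta_j}{\log(e/\eta_j)},\qquad\text{where }\eta_j=\sigma_n\{\dd_jf\ne0\}.
\end{equation}
\end{theorem}

Terms with $\eta_j=0$ are omitted, here and below. Given an equivalence relation $\mathscr R$ on $\cube_n$, let $\rho_{\mathscr R}$ be the shortest path metric on $\cube_n/\mathscr R$, two distinct classes being adjacent when an edge of the cube joins them. Let $\partial_j\mathscr R$ be the set of those $x$ which are not equivalent to $x^j$.

\begin{corollary}\label{cor:quotient}
Let $1<p<\min\{p_\M,2\}$. For every $n$ and every equivalence relation $\mathscr R$ on $\cube_n$ with at least two classes,
\[
c_\M(\cube_n/\mathscr R)\gtrsim_{\M,p}\Big(\E\,\rho_{\mathscr R}([x],[y])^p\Big)^{1/p}\Big(\sum_{j=1}^n\frac{\sigma_n(\partial_j\mathscr R)}{\log\big(e/\sigma_n(\partial_j\mathscr R)\big)}\Big)^{-1/p}.
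\]
\end{corollary}

This is the conclusion that \cite[Section~1.6]{CE23} draws from the hypothesis of Talagrand type. By Theorem~\ref{thm:compare}(iii), it holds with some $p>1$ for every target which does not contain the cubes uniformly. For Banach spaces of type $s<2$, the results of \cite{CE23} give the exponent $s$ with at most the power $s/2$ of the logarithm. Here the exponent is any $p<s$, and the logarithm has its full power.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects three lemmas. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, Theorem~\ref{thm:compare} in Section~\ref{sec:compare}, and Theorems~\ref{thm:mp} and~\ref{thm:example} in Section~\ref{sec:mp}. Section~\ref{sec:kkl} treats influences and quotients. Section~\ref{sec:remarks} gives some applications and lists what we have not been able to prove.

\section{Some preliminary lemmas}\label{sec:prelim}

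For $t>0$, let $\xi_1(t),\dots,\xi_n(t)$ be independent signs of mean $e^{-t}$, and put
\[
\delta_j(t)=\frac{\xi_j(t)-e^{-t}}{\sqrt{1-e^{-2t}}}.
\]
The heat semigroup is $P_tg(x)=\E_\xi\, g(x_1\xi_1(t),\dots,x_n\xi_n(t))$. Write $\partial_jg(x)=\frac12(g(x)-g(x^j))$. We use the following estimate from \cite{IVV20}, in the form given in \cite[Section~3]{CE23}. If $g$ takes values in a Banach space, $r\in[1,\infty)$ and $t>0$, then
\begin{equation}\label{eq:ivv}
\Big\|\frac{\partial}{\partial t}P_tg\Big\|_{L_r(\sigma_n)}\le\frac1{\sqrt{e^{2t}-1}}\Big(\E\Big\|\sum_{j=1}^n\delta_j(t)\partial_jg(x)\Big\|^r\Big)^{1/r},
\end{equation}
where $x$ is independent of $\delta(t)$. Its scalar consequence below is known; see \cite{Tal93,BELP08}.

\begin{lemma}\label{lem:scalar}
If $r\in[1,2]$ and $g:\cube_n\to\R$, then $\|g-\E g\|_{L_r(\sigma_n)}\le\big\||\nabla g|_2\big\|_{L_r(\sigma_n)}$.
\end{lemma}

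\begin{proof}
The variables $\delta_j(t)$ are orthonormal and $r\le2$. Hence, for fixed $x$, the $L_r$ norm of $\sum_j\delta_j(t)\partial_jg(x)$ is at most $\frac12|\nabla g|_2(x)$. Integrating \eqref{eq:ivv} over $t$ and using $\int_0^\infty(e^{2t}-1)^{-1/2}\,dt=\pi/2$, we get the claim with constant $\pi/4$.
\end{proof}

Applying a scalar inequality to a distance function lets one change the moment in \eqref{eq:grad}. This device is in the spirit of Matou\v sek's extrapolation \cite{Mat97}.

\begin{lemma}\label{lem:moments}
If $\M$ has gradient type $p\in[1,2]$ with constant $T$, then
\[
\forall\,r\in[1,2],\qquad\|\D f\|_{L_r(\sigma_n)}\le(T+2)\big\||\nabla f|_p\big\|_{L_r(\sigma_n)}.
\]
In particular, $\M$ has Enflo type $p$ and BMW type $p$.
\end{lemma}

\begin{proof}
The real function $g=\D f$ satisfies $\dd_jg(x)\le\dd_jf(x)+\dd_jf(-x)$. Since $p\le2$,
\begin{equation}\label{eq:graddiag}
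|\nabla g|_2(x)\le|\nabla f|_p(x)+|\nabla f|_p(-x).
\end{equation}
In the bound $\|g\|_{L_r}\le\E g+\|g-\E g\|_{L_r}$, estimate the first term by \eqref{eq:grad} and the second by Lemma~\ref{lem:scalar}. The choice $r=p$ gives \eqref{eq:enflo}. The choice $r=2$ gives \eqref{eq:bmw}, because $|\nabla f|_p\le n^{1/p-1/2}|\nabla f|_2$.
\end{proof}

\begin{lemma}\label{lem:faces}
Suppose that \eqref{eq:grad} holds for all $\M$-valued maps on cubes of dimension at most $n$. Let $S\subseteq[n]$ be a random set, independent of $x$, with $\mathbb P\{j\in S\}=s_j$. Then every $f:\cube_n\to\M$ satisfies
\[
\E\,d\big(f(x),f(x^S)\big)\le T\,\E\Big(\sum_{j=1}^ns_j(\dd_jf)^p\Big)^{1/p}.
\]
\end{lemma}

\begin{proof}
Fix $S$ and the coordinates of $x$ outside $S$, and apply \eqref{eq:grad} to the restriction of $f$ to this face. After averaging, the left side is at most $T\,\E(\sum_{j\in S}\dd_jf(x)^p)^{1/p}$. Now apply Jensen's inequality in $S$ for each fixed $x$.
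\end{proof}

\section{From the failure of type to cubes}\label{sec:main}

The proof of Theorem~\ref{thm:main} has two steps. We first show that the distances on a random subcube are close to a function of the Hamming distance. We then find a scale at which this function grows fast enough. The use of concentration to produce symmetric structures goes back to Milman \cite{Mil71} and Amir and Milman \cite{AM80}. Grouping the coordinates of an extremal map into blocks is an idea of \cite{BMW86}.

\subsection{Distances on random subcubes}
Fix $f:\cube_n\to\M$. For $s\in[0,1]$ let
\[
u(s)=\E\,d\big(f(x),f(x^S)\big),
\]
where $S$ is independent of $x$ and contains each $j$ independently with probability $s$. Then $u(0)=0$ and $u(1)=\E\,\D f$. Moreover,
\begin{equation}\label{eq:subadd}
u(s+s')\le u(s)+u(s')\qquad\text{whenever }s+s'\le1.
\end{equation}
To see this, place each $j$ independently in $S$, in $S'$ or in neither, with probabilities $s$, $s'$ and $1-s-s'$. Apply the triangle inequality through $f(x^S)$, noting that $x^S$ is uniform and independent of $S'$.

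Let $N=2^m$. Choose labels $b_1,\dots,b_n$ uniformly in $[N]$, independently of each other and of $x$. For $A\subseteq[N]$ put
\[
x_A=x^{\{j:\ b_j\in A\}}.
\]
Each $x_A$ is uniform on $\cube_n$ and independent of the labels.

\begin{lemma}\label{lem:conc}
For all $A,B\subseteq[N]$,
\[
\E\Big|d\big(f(x_A),f(x_B)\big)-u\Big(\frac{|A\triangle B|}N\Big)\Big|\le2\sqrt{m+1}\;\E|\nabla f|_2.
\]
\end{lemma}

\begin{proof}
Encode each label by $m$ signs. Then $g=d(f(x_A),f(x_B))$ is a real function on $\cube_{n(m+1)}$. The point $x_B$ is obtained from $x_A$ by changing the signs of those $j$ with $b_j\in A\triangle B$, so $\E g=u(|A\triangle B|/N)$.

There are $m+1$ variables attached to each $j$. Changing one of them alters $x_A$ and $x_B$ at most in the $j$th coordinate, so it alters $g$ by at most $\dd_jf(x_A)+\dd_jf(x_B)$. Therefore
\[
|\nabla g|_2\le\sqrt{m+1}\,\big(|\nabla f|_2(x_A)+|\nabla f|_2(x_B)\big),
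\]
and the claim follows from Lemma~\ref{lem:scalar} with $r=1$.
\end{proof}

The error in Lemma~\ref{lem:conc} is a multiple of the right side of \eqref{eq:grad}, with a factor independent of $n$. It is therefore negligible as soon as $f$ violates \eqref{eq:grad} with a large constant.

\subsection{The choice of a scale}
The following is a finite form of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:finite}
For every integer $k\ge2$ and every $\e\in(0,1)$ there is $K=K(k,\e)$ with the following property. Let $p\in(1,2]$, and suppose that $\M$ does not have gradient type $p$ with constant $K$. Then there are $\lambda>0$, a map $\phi:\cube_k\to\M$ and numbers $\omega_0=0,\ \omega_1=1,\ \omega_2,\dots,\omega_k$ such that $(1-\e)j^{1/p}\le\omega_j\le j$ for all $j\le k$ and
\[
\forall\,z,z'\in\cube_k,\qquad\big|\lambda^{-1}d\big(\phi(z),\phi(z')\big)-\omega_{\rho(z,z')}\big|\le\e.
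\]
\end{proposition}

\begin{proof}
Choose $R\in\N$, then $N=2^m$, and then $K$, so that
\[
2(1-\e)^R<\frac1{32k},\qquad N\ge16k^{R+1},\qquad K=\frac{2N\,4^{k+1}\sqrt{m+1}}{\e}.
\]
Let $T_n$ be the least constant for which \eqref{eq:grad} holds on all cubes of dimension at most $n$. It is finite, since $\E\,\D f\le\E|\nabla f|_1\le n\,\E|\nabla f|_p$. By hypothesis $T_n>K$ for some $n$. Choose a map $f$, on a cube of dimension at most $n$, with $\E\,\D f>\frac12T_n\,\E|\nabla f|_p$. After rescaling the metric we may assume that $u(1)=\E\,\D f=1$. Then
\begin{equation}\label{eq:smallgrad}
\E|\nabla f|_2\le\E|\nabla f|_p<\frac2{T_n}<\frac2K,
\end{equation}
and Lemma~\ref{lem:faces} gives
\begin{equation}\label{eq:uupper}
\forall\,s\in[0,1],\qquad u(s)\le T_n\,s^{1/p}\,\E|\nabla f|_p\le2s^{1/p}.
\end{equation}

For $0<s\le\frac1{16}$, write $1=as+s'$ with $a\in\N$ and $0\le s'<s$. By \eqref{eq:subadd}, \eqref{eq:uupper} and $p\le2$, we have $1\le au(s)+2\sqrt{s'}\le u(s)/s+\frac12$. Thus
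\begin{equation}\label{eq:ulower}
\forall\,s\in\big(0,\tfrac1{16}\big],\qquad u(s)\ge\frac s2.
\end{equation}

Put $G(s)=u(s)/s^{1/p}$. We claim that some positive multiple $s$ of $1/N$, with $s\le\frac1{16k}$, satisfies
\begin{equation}\label{eq:good}
\forall\,j\in[k],\qquad G(js)\ge(1-\e)G(s).
\end{equation}
The argument is that of the rising sun lemma. Suppose that there is no such $s$, and set $s_0=1/N$. As long as $s_i\le\frac1{16k}$, choose $j_i\in\{2,\dots,k\}$ with $G(j_is_i)<(1-\e)G(s_i)$ and set $s_{i+1}=j_is_i$. The process stops at an index $\ell$ with $\frac1{16k}<s_\ell\le\frac1{16}$. Since $s_\ell\le k^\ell/N$, the choice of $N$ forces $\ell>R$. By \eqref{eq:uupper},
\[
G(s_\ell)\le2(1-\e)^R<\frac1{32k}.
\]
On the other hand, \eqref{eq:ulower} gives $G(s_\ell)\ge u(s_\ell)\ge s_\ell/2>\frac1{32k}$. This contradiction proves the claim.

Fix $s$ as in \eqref{eq:good}, and put $\lambda=u(s)$ and $\omega_j=u(js)/u(s)$. The required bounds on $\omega_j$ are \eqref{eq:good} and \eqref{eq:subadd}. Also $\lambda\ge\frac1{2N}$ by \eqref{eq:ulower}. Choose disjoint sets $A_1,\dots,A_k\subseteq[N]$ of size $sN$, and define a random map by
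\[
\phi(z)=f\big(x_{A(z)}\big),\qquad A(z)=\bigcup_{l:\ z_l=-1}A_l\qquad(z\in\cube_k).
\]
We have $|A(z)\triangle A(z')|/N=s\rho(z,z')$. Hence Lemma~\ref{lem:conc} and \eqref{eq:smallgrad} yield
\[
\E\sum_{z,z'\in\cube_k}\big|d\big(\phi(z),\phi(z')\big)-\lambda\omega_{\rho(z,z')}\big|\le\frac{4^{k+1}\sqrt{m+1}}K=\frac\e{2N}\le\e\lambda.
\]
Any outcome for which the sum does not exceed its mean is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that (a) fails. For each $k\ge2$, apply Proposition~\ref{prop:finite} with $\e=1/k$ to obtain $\lambda_k$, $\phi_k$ and $(\omega^{(k)}_j)_{j\le k}$. Pass to a subsequence along which $\omega_j^{(k)}$ converges for every $j$, and call the limit $\omega(j)$. Then $\omega(1)=1$ and $j^{1/p}\le\omega(j)\le j$.

Fix $n$ and restrict $\phi_k$ to an $n$-dimensional face. Along the subsequence,
\[
\lambda_k^{-1}d\big(\phi_k(z),\phi_k(z')\big)\longrightarrow\omega\big(\rho(z,z')\big)\qquad(z,z'\in\cube_n).
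\]
Hence $\omega\circ\rho$ is a metric on $\cube_n$ and $c_\M(\cube_n,\omega\circ\rho)=1$. This proves (b).

If $\M$ does not have Enflo type $p$, then (a) fails by Lemma~\ref{lem:moments}. The bound \eqref{eq:upper} then follows from (b), since $n^{1/p-1}j\le\omega(j)\le j$ for $j\le n$.
\end{proof}

\section{Comparison of the notions of metric type}\label{sec:compare}

We shall repeatedly use the following observation. If $\M$ contains the $\omega$-cubes and satisfies \eqref{eq:weak} with exponent $p$ and constant $T$, then
\begin{equation}\label{eq:obs}
\forall\,n\in\N,\qquad\omega(n)\le Tn^{1/p}.
\end{equation}
It is obtained by applying \eqref{eq:weak} to embeddings whose distortions tend to $1$.

For exponents above $2$ we need to recognize $\M$ as a snowflake. The chain argument in the next lemma is of a familiar kind; compare \cite{TW05}.

\begin{lemma}\label{lem:snow}
Let $2<q<p$, and suppose that $(\M,d)$ satisfies \eqref{eq:weak} with exponent $p$. Then there are $K<\infty$ and a metric $d'$ on $\M$ with $K^{-1}d^{q/2}\le d'\le d^{q/2}$.
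\end{lemma}

\begin{proof}
Let $a_0,\dots,a_m\in\M$ with $m\ge1$. Put $n=16m^2$ and define $f(x)=a_{h(x)}$ on $\cube_n$, where
\[
h(x)=\min\Big\{m,\max\Big\{0,\frac12\sum_{j=1}^nx_j\Big\}\Big\}.
\]
The function $h$ is integer-valued and changes by at most $1$ along an edge. By the Paley--Zygmund inequality, $|\sum_jx_j|\ge2m$ with probability at least $3/16$. On this event $\D f(x)=d(a_0,a_m)$. So \eqref{eq:weak} gives
\begin{equation}\label{eq:chain}
d(a_0,a_m)\le22\,T\,m^{2/p}\max_{i\in[m]}d(a_{i-1},a_i).
\end{equation}

Put $\alpha=q/2$. Since $1/\alpha>2/p$, there is an integer $K\ge2$ with $22\,T(2K)^{2/p}\le K^{1/\alpha}$. We show by induction on $m$ that
\begin{equation}\label{eq:chain2}
d(a_0,a_m)^\alpha\le K\sum_{i=1}^md(a_{i-1},a_i)^\alpha.
\end{equation}
The case $m=1$ is clear. In general, we may rescale so that the sum equals $1$. For each $l\in[K-1]$, mark the first step at which the partial sum reaches $l/K$. There are between $1$ and $K-1$ marked steps, and each has length at most $1$. The other steps form at most $K$ runs, each contributing at most $1/K$ to the sum. By the inductive hypothesis, the endpoints of each run are at distance at most $1$. Thus $a_0$ and $a_m$ are joined by a chain of at most $2K$ steps of length at most $1$. Now \eqref{eq:chain} gives $d(a_0,a_m)\le K^{1/\alpha}$, which proves \eqref{eq:chain2}.

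Finally, let $d'(a,b)$ be the infimum of $\sum_id(a_{i-1},a_i)^\alpha$ over all chains from $a$ to $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
Suppose first that $1<q\le2$. By \eqref{eq:obs}, alternative (b) of Theorem~\ref{thm:main} cannot hold with exponent $q$. Hence $\M$ has gradient type $q$, as it also does when $q=1$. Lemma~\ref{lem:moments} gives Enflo type $q$ and BMW type $q$.

Now let $q>2$, and take $d'$ from Lemma~\ref{lem:snow}. Suppose that $(\M,d')$ satisfies alternative (b) with exponent $2$. Then for every $n$ there are $\lambda>0$ and a map $\cube_n\to\M$ whose edges are at most $2\lambda$ and whose diagonals are at least $\lambda\sqrt n$, both in the metric $d'$. In the metric $d$, its edges are at most $(2K\lambda)^{2/q}$ and its diagonals are at least $\lambda^{2/q}n^{1/q}$. This contradicts \eqref{eq:weak} for large $n$. So $(\M,d')$ has Enflo type $2$. As $(d')^2$ is comparable to $d^q$, the space $(\M,d)$ has Enflo type $q$.

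Assertions (i) and (ii) follow, because both \eqref{eq:enflo} and \eqref{eq:bmw} imply \eqref{eq:weak}. If $p_\M=1$, then \eqref{eq:upper} holds for every $p\in(1,2]$, so $c_\M(\cube_n)=1$. If $p_\M>1$, then $c_\M(\cube_n)\to\infty$ by \eqref{eq:lower}. This proves (iii).
\end{proof}

\section{Cubes at the critical exponent}\label{sec:mp}

\subsection{Proof of Theorem~\ref{thm:mp}}
Theorem~\ref{thm:compare}(i) shows that $p_\M\le2$. If $p_\M=2$, let $\omega$ be the gauge given by Theorem~\ref{thm:main} with $p=2$. Otherwise, for each $p\in(p_\M,2]$ that theorem gives a gauge $\omega_p$ with $j^{1/p}\le\omega_p(j)\le j$. Let $\omega$ be a pointwise limit of these gauges along a sequence $p\downarrow p_\M$. For fixed $n$, the distortion of the identity between $(\cube_n,\omega_p\circ\rho)$ and $(\cube_n,\omega\circ\rho)$ tends to $1$. So, in both cases, $\M$ contains the $\omega$-cubes and $\omega(j)\ge j^{1/p_\M}$.

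The space $\M$ satisfies \eqref{eq:weak} for exponents $q\le p_\M$ arbitrarily close to $p_\M$. By \eqref{eq:obs}, this gives the upper bound in \eqref{eq:gauge}. Applying the same inequalities to an embedding of $(\cube_n,\|\cdot\|_r)$ shows that its distortion is $\gtrsim_{\M,q}n^{1/r-1/q}$, which is the lower bound in \eqref{eq:exponent}. Since $\|x-y\|_r=2\rho(x,y)^{1/r}$, we also have
\[
c_\M\big(\cube_n,\|\cdot\|_r\big)\le\max_{j\in[n]}\frac{\omega(j)}{j^{1/r}}\cdot\max_{j\in[n]}\frac{j^{1/r}}{\omega(j)}\le n^{\frac1r-\frac1{p_\M}}\max_{j\in[n]}\frac{\omega(j)}{j^{1/p_\M}}.
\]
The last maximum is $n^{o(1)}$ by \eqref{eq:gauge}. If $\M$ has Enflo type $p_\M$ or BMW type $p_\M$, this maximum is bounded, by \eqref{eq:obs}. \qed

\subsection{Proof of Theorem~\ref{thm:example}}
We construct a gauge which grows with exponent $1/p$ on average, but which is constant on long stretches that cannot be avoided.

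Define words $W_i$ in the letters $0$ and $1$ by
\[
W_0=1,\qquad W_{i+1}=\underbrace{W_i\cdots W_i}_{m_i}\,\underbrace{0\cdots0}_{\ell_i}.
\]
Let $\theta_i$ be the proportion of ones in $W_i$. Then $\theta_0=1$ and $\theta_{i+1}=\theta_i\big(1+\frac{\ell_i}{m_i|W_i|}\big)^{-1}$. The ratio $\ell_i/m_i$ can be any positive rational number, and both integers can be taken as large as we wish. So we may arrange that $\theta_i\downarrow1/p$ and $\ell_i\ge i+3$.

Let $w_1w_2\cdots$ be the infinite word having every $W_i$ as a prefix. Let $\Theta:[0,\infty)\to[0,\infty)$ be continuous, with $\Theta(0)=0$ and slope $w_l$ on $[l-1,l]$. For every $i$, the infinite word is a concatenation of copies of $W_i$ and of zeros. This has two consequences. First,
\begin{equation}\label{eq:slope}
\forall\,t,L\ge0,\qquad\Theta(t+L)-\Theta(t)\le\theta_iL+2|W_i|.
\end{equation}
Second, every interval $[t,t+2|W_{i+1}|]$ contains an interval of length $\ell_i$ on which $\Theta$ is constant. Indeed, either $[t,t+\ell_i]$ is such an interval, or it overlaps a letter $1$. In the latter case, use the final zeros of the copy of $W_{i+1}$ containing that letter.

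Put $\omega(0)=0$ and $\omega(j)=2^{\Theta(\log_2j)}$ for $j\ge1$. Then $\omega$ is nondecreasing and $\omega(j)/j$ is nonincreasing, so $\omega$ is subadditive. Let $\M$ be the set of finite subsets of $\N$, with the metric $d(A,B)=\omega(|A\triangle B|)$.

We check that $p_\M=p$. The space $\M$ contains the $\omega$-cubes, and $\omega(n)\ge n^{1/p}$ when $n=2^{|W_i|}$. So $p_\M\le p$ by \eqref{eq:obs}. Conversely, let $f:\cube_n\to\M$ be nonconstant and let $b=\max_{j,x}|f(x)\triangle f(x^j)|$. Its longest edge has length $\omega(b)$, and \eqref{eq:slope} gives
\[
\D f\le\omega(nb)\le4^{|W_i|}n^{\theta_i}\omega(b).
\]
Thus \eqref{eq:weak} holds with exponent $1/\theta_i$ for every $i$, and Theorem~\ref{thm:compare} yields $p_\M\ge p$.

Finally, let $n=2^h$ and suppose that $\phi:\cube_n\to\M$ satisfies
\[
\lambda\rho(x,y)^{1/r}\le d\big(\phi(x),\phi(y)\big)\le\lambda D\rho(x,y)^{1/r}
\]
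for all $x,y$. For $0\le l\le h$ put
\[
t_l=\log_2\max\big\{|\phi(x)\triangle\phi(y)|:\ \rho(x,y)\le2^l\big\}.
\]
The triangle inequality gives $0\le t_{l+1}-t_l\le1$. Since $\lambda2^{l/r}\le2^{\Theta(t_l)}\le\lambda D2^{l/r}$, we also have
\begin{equation}\label{eq:increments}
\forall\,l\le l',\qquad\Theta(t_{l'})-\Theta(t_l)\ge\frac{l'-l}r-\log_2D.
\end{equation}
Fix $i$, and suppose that $h/r-\log_2D\ge2|W_{i+1}|$. As $\Theta$ is $1$-Lipschitz, \eqref{eq:increments} shows that $t_h-t_0\ge2|W_{i+1}|$. So $[t_0,t_h]$ contains an interval of length $\ell_i$ on which $\Theta$ is constant. This interval contains two points $t_l$ and $t_{l'}$ with $l'-l\ge\ell_i-2$. Now \eqref{eq:increments} gives $\log_2D\ge(\ell_i-2)/r$. In all cases, therefore,
\[
\log_2D\ge\min\Big\{\frac hr-2|W_{i+1}|,\ \frac{\ell_i-2}r\Big\}.
\]
Let $h\to\infty$ and then $i\to\infty$. Since $c_\M(\cube_n,\|\cdot\|_r)$ is nondecreasing in $n$, it tends to infinity. \qed

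\section{Influence inequalities in spaces without cubes}\label{sec:kkl}

We follow the semigroup proofs of Talagrand's inequality in \cite{CL12,CE23}. The values of $f$ can no longer be averaged, so we differentiate the mean distance instead. The only outside ingredient in the next lemma is Bonami's hypercontractive inequality \cite{Bon70}, which states that $\|P_tg\|_{L_2(\sigma_n)}\le\|g\|_{L_{1+e^{-2t}}(\sigma_n)}$ for real $g$.

\begin{lemma}\label{lem:flow}
Let $\Phi:\cube_n\times\cube_n\to\R$. For each $j$, let $c_j\ge0$ and let $A_j\subseteq\cube_n$ be invariant under $x\mapsto x^j$. Suppose that, for all $x,y$ and $j$,
\begin{equation}\label{eq:square}
\Phi(x,y^j)+\Phi(x^j,y)-\Phi(x,y)-\Phi(x^j,y^j)\le2c_j\one_{A_j}(x)\one_{A_j}(y).
\end{equation}
Put $\eta_j=\sigma_n(A_j)$ and $L_j=\log(e/\eta_j)$. For $\mathbf s\in[0,\frac12]^n$ let $U(\mathbf s)=\E\,\Phi(x,x^S)$, where $S$ is independent of $x$ and contains each $j$ independently with probability $s_j$. Then
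\[
\E\,\Phi(x,y)\le U(\mathbf s)+2\sum_{j:\ s_j<1/2}\frac{c_j\eta_j}{L_j}\,e^{-s_jL_j}.
\]
\end{lemma}

\begin{proof}
The function $U$ is affine in each variable. With $z=x^{S\setminus\{j\}}$, we have
\[
\frac{\partial U}{\partial s_j}=\E\big[\Phi(x,z^j)-\Phi(x,z)\big].
\]
The pairs $(x,z)$ and $(x^j,z^j)$ have the same law. Averaging the two resulting expressions, and using \eqref{eq:square} and the invariance of $A_j$, we get
\[
\frac{\partial U}{\partial s_j}\le c_j\,\mathbb P\{x\in A_j,\ x^S\in A_j\}=c_j\sum_{B\subseteq[n]}\widehat{\one_{A_j}}(B)^2\prod_{i\in B}(1-2s_i),
\]
where the hat denotes Walsh coefficients. Suppose that $\min_is_i\ge\tau$ for some $\tau\in[0,\frac12)$, and define $t$ by $e^{-2t}=1-2\tau$. The last sum is then at most
\[
\|P_t\one_{A_j}\|_{L_2(\sigma_n)}^2\le\eta_j^{1/(1-\tau)}\le\eta_j^{1+\tau}\le2\eta_je^{-\tau L_j}.
\]
Now integrate along the path $\tau\mapsto(\max\{s_i,\tau\})_{i=1}^n$, $\tau\in[0,\frac12]$. Its $j$th coordinate moves only when $\tau>s_j$, and at its endpoint $U$ equals $\E\,\Phi(x,y)$.
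\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kkl}]
Fix $q$ with $p<q<\min\{p_\M,2\}$. By Theorem~\ref{thm:compare}, $\M$ has gradient type $q$ with some constant $T$. Put $b_j=\|\dd_jf\|_\infty$, $A_j=\{\dd_jf\ne0\}$ and $L_j=\log(e/\eta_j)$. We may assume that $f$ is nonconstant, and rescale the metric so that
\[
\sum_j\frac{b_j^p\eta_j}{L_j}=1.
\]

We first bound the mean distance. Let $\Phi(x,y)=d(f(x),f(y))$. The four terms on the left of \eqref{eq:square} can be paired in two ways, and the triangle inequality bounds their sum by $2\min\{\dd_jf(x),\dd_jf(y)\}$. So \eqref{eq:square} holds with $c_j=b_j$. Choose
\[
s_j=\min\Big\{\frac12,\ \frac{\log^+(1/b_j)}{L_j}\Big\},
\]
with $s_j=0$ if $\eta_j=0$. When $s_j<\frac12$ we have $b_je^{-s_jL_j}=b_j\min\{1,b_j\}\le b_j^p$. Lemma~\ref{lem:flow} therefore gives $\E\,\Phi(x,y)\le U(\mathbf s)+2$. By Lemma~\ref{lem:faces}, Jensen's inequality and the bound $b^{q-p}\log^+(1/b)\le1/(q-p)$,
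\[
U(\mathbf s)\le T\Big(\sum_js_jb_j^q\eta_j\Big)^{1/q}\le T(q-p)^{-1/q}.
\]
Hence there is a point $o$ in the range of $f$ such that $g(x)=d(f(x),o)$ satisfies
\begin{equation}\label{eq:mean}
\E g\le2+T(q-p)^{-1/q}.
\end{equation}

It remains to control the fluctuations of $g$. As in the treatment of $L_1$ in \cite{CE23}, we use Schoenberg's theorem \cite{Sch38}. It provides $\psi:\R\to\ell_2$ with $\|\psi(a)-\psi(b)\|_2^2=|a-b|^p$. Put $H=\psi\circ g$ and
\[
\Phi(x,y)=|g(x)-g(y)|^p=\|H(x)-H(y)\|_2^2.
\]
The left side of \eqref{eq:square} now equals $2\langle H(x)-H(x^j),H(y)-H(y^j)\rangle$. Since $\dd_jg\le b_j\one_{A_j}$, condition \eqref{eq:square} holds with $c_j=b_j^p$. Lemma~\ref{lem:flow} with $\mathbf s=0$ gives $\E|g(x)-g(y)|^p\le2$, so $\|g-\E g\|_{L_p(\sigma_n)}\le2$. Together with \eqref{eq:mean} and $d(f(x),f(y))\le g(x)+g(y)$, this yields
\[
\Big(\E\,d\big(f(x),f(y)\big)^p\Big)^{1/p}\le8+2T(q-p)^{-1/q}.\qedhere
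\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quotient}]
Suppose that $\phi:\cube_n/\mathscr R\to\M$ multiplies every distance by a factor in $[\lambda,\lambda D]$, and put $f(x)=\phi([x])$. Then $\{\dd_jf\ne0\}=\partial_j\mathscr R$ and $\|\dd_jf\|_\infty\le\lambda D$. Moreover $d(f(x),f(y))\ge\lambda\rho_{\mathscr R}([x],[y])$. Substituting in \eqref{eq:kkl} gives the lower bound on $D$.
\end{proof}

\begin{remark}
The $L_1$--$L_r$ inequalities of \cite{CE23} also pass to metric targets. It is proved in \cite[Section~5.3]{CE23} that, for real $g$ and $r\in(1,\infty)$,
\[
\|g-\E g\|_{L_r}\lesssim_r\big\||\nabla g|_2\big\|_{L_r(\log L)^{-r/2}},
\]
where the Orlicz norm is defined by a Young function equal to $t^r\log^{-r/2}(e+t)$ for large $t$. This norm dominates a multiple of the $L_1$ norm. Taking $g=\D f$ and using \eqref{eq:grad} and \eqref{eq:graddiag}, we see that every space of gradient type $p$ satisfies
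\[
\|\D f\|_{L_r}\lesssim_{\M,p,r}\big\||\nabla f|_p\big\|_{L_r(\log L)^{-r/2}}.
\]
\end{remark}

\section{Concluding remarks and open problems}\label{sec:remarks}

\subsection{Finite tests for Enflo type}
For $\e<\frac12$, the map in Proposition~\ref{prop:finite} has distortion at most $\frac{1+\e}{1-2\e}k^{1-1/p}$. So if $p\in(1,2]$ and $c_\M(\cube_k)\ge(1+\delta)k^{1-1/p}$ for one $k\ge2$ and some $\delta>0$, then $\M$ has Enflo type $p$ with a constant depending only on $k$ and $\delta$.

For example, a metric space is Ptolemaic if any four of its points satisfy
\[
d(a,c)\,d(b,e)\le d(a,b)\,d(c,e)+d(a,e)\,d(b,c).
\]
This forces $c_\M(\cube_2)\ge\sqrt2$. Hence every Ptolemaic space has Enflo type $p$ for all $p<2$. The test says nothing at $p=2$.

\begin{question}
Does every Ptolemaic metric space have Enflo type $2$?
\end{question}

\subsection{Unions}
Let $1<q<p\le2$, and suppose that $\M$ is the union of two subsets of Enflo type $p$. Then $\M$ has Enflo type $q$. Otherwise $\M$ contains the $\omega$-cubes for a gauge with $\omega(j)\ge j^{1/q}$. Fix $k$, and embed a cube of very large dimension with distortion at most $2$ and scaling factor $\lambda$. Regard its vertices as sets of coordinates. By Ramsey's theorem there are $2k$ coordinates all of whose $k$-element subsets are mapped into the same part of $\M$. Split these coordinates into $k$ pairs. The transversals of the pairs form a copy of $\cube_k$, whose image has edges at most $2\lambda\omega(2)\le4\lambda$ and diagonals at least $\lambda k^{1/q}$. For large $k$ this contradicts \eqref{eq:weak}.

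\subsection{The endpoint}\label{sec:endpoint}
One cannot take $q=p$ in Theorem~\ref{thm:compare}. For $p\in(1,2)$, Tzafriri \cite{Tza79} constructed a Banach space $X$ without Rademacher type $p$ in which
\[
\E\Big\|\sum_{j=1}^nx_jv_j\Big\|\lesssim_Xn^{1/p}\max_j\|v_j\|
\]
for all $n$ and all $v_1,\dots,v_n\in X$. This space does not have Enflo type $p$, but it satisfies \eqref{eq:weak}. To see this, apply \eqref{eq:ivv} with $r=1$ and symmetrize the variables $\delta_j(t)$. They become independent signs multiplied by $2(1-e^{-2t})^{-1/2}$, supported on a random set of expected size $n(1-e^{-2t})/2$. By Jensen's inequality,
\[
\E\,\D f\le2\,\E\|f-\E f\|\lesssim_Xn^{1/p}\max_{j,x}\dd_jf(x)\int_0^\infty\frac{(1-e^{-2t})^{\frac1p-\frac12}}{\sqrt{e^{2t}-1}}\,dt,
\]
and the integral is finite.

\subsection{Talagrand type}
In the language of \cite{CE23}, inequality \eqref{eq:kkl} is the Talagrand type inequality for the Young function $t^p/\log(e+t)$, with each $\dd_jf$ replaced by the least multiple of an indicator that dominates it. This is all that is needed for quotients. We have not proved the unrestricted inequality. Our argument assigns one noise level to each coordinate, which is not enough when a single $\dd_jf$ takes values at many different scales.

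\begin{question}
Let $1<p<\min\{p_\M,2\}$. Is there $\delta>0$ such that every $f:\cube_n\to\M$ satisfies
\[
\E\,d\big(f(x),f(y)\big)^p\lesssim_{\M,p}\sum_{j=1}^n\|\dd_jf\|^p_{L_p(\log L)^{-\delta}}\ ?
\]
\end{question}

\end{document}
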